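# Infinitely many positive solutions of Yamabe-type equations without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge4$, and let $-\Delta+q$ be coercive. We prove that if $q$ exceeds $\frac{n-2}{4(n-1)}\mathrm{Scal}_g$ somewhere, then $-\Delta u+qu=u^{(n+2)/(n-2)}$ has infinitely many positive solutions. No symmetry, smallness, nondegeneracy or topological assumption is made, and $q$ need only lie in $L^{n/2}$. For bounded $q$ the solution set is noncompact, which is a converse to Druet's compactness theorem. On $\mathbb R^n$, $n\ge4$, the result removes the smallness assumption from the theorem of Benci and Cerami and gives infinitely many solutions in place of one.

## 1. Introduction

Let $(M,g)$ be a smooth closed connected Riemannian $n$-manifold with scalar curvature $R$. Put $2^*=\frac{2n}{n-2}$, $p=2^*-1$ and $c_n=\frac{n-2}{4(n-1)}$. We study

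$$Lu:=-\Delta u+qu=u^p,\qquad u>0. \tag{1}$$

We call $L$ *coercive* if $Q(u):=\int_M(|\nabla u|^2+qu^2)\ge c\|u\|_{H^1}^2$ for some $c>0$. Solutions are weak solutions in $H^1(M)$ that are positive almost everywhere. They are smooth and everywhere positive if $q$ is smooth.

Let $S$ be the best constant in $\|\nabla u\|_2^2\ge S\|u\|_{2^*}^2$ on $\mathbb R^n$. We normalize the energy so that a standard bubble has energy one:
$$E(u)=S^{-n/2}\int_M u^{2^*}.$$

### Previous results

*Existence.* Aubin [A] found a solution when $n\ge4$, $L$ is coercive and $q<c_nR$ somewhere. The case $q\equiv c_nR$ is the Yamabe problem [A, Sc]. Bahri and Brezis [BB] asked whether coercivity always suffices, and proved this for $n\le5$. The recent preprint [P] proves the existence of a solution in all dimensions, for every smooth $q$ with $L$ coercive.

*Compactness.* Druet [D3] proved that the solution set is compact if $q$ is smooth and $q<c_nR$ everywhere. For $q\equiv c_nR$, both compactness and noncompactness occur [KMS, Br]. For $n\ge4$ and $n\neq6$, blow-up with bounded energy requires $q=c_nR$ at some point [D2]. Robert and Vétois [RV] constructed such blow-up after perturbing $q$.

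*Multiplicity.* On the round sphere with constant $q>c_nR$, there are infinitely many solutions, with unbounded energy. This is due to Chen, Wei and Yan [CWY] for $n\ge5$, and to Vétois and Wang [VW] for $n=4$. These papers and [PWY] also treat potentials on $\mathbb R^n$ with rotational symmetry. The constructions place bubbles at the vertices of a regular polygon, and they depend on that symmetry.

To my knowledge, it has remained open whether this multiplicity and noncompactness hold for a general manifold and a general fixed potential above the threshold $c_nR$. We show that they do.

### New results

Our hypothesis is the following.

> **(H)** There is $\delta_0>0$ such that $q\ge c_nR+\delta_0$ a.e. on some nonempty open set.

For continuous $q$, this says that $q>c_nR$ at one point.

**Theorem 1.** *Let $n\ge4$ and $q\in L^{n/2}(M)$. Suppose that $L$ is coercive and that (H) holds. Then there are solutions $u_j$ of (1) and integers $\ell_j$ such that*
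$$0<E(u_j)-\ell_j\longrightarrow0 .$$
*In particular, (1) has infinitely many solutions with pairwise different energies.*

**Theorem 2.** *Let $(u_j)$ be as in Theorem 1.*

*(a) If $q\in L^\infty(M)$, then $\|u_j\|_\infty\to\infty$.*

*(b) If $q\in C^1(M)$, $q>c_nR$ everywhere and $n\ne6$, then $E(u_j)\to\infty$.*

Thus, for smooth $q$ with $L$ coercive and $n\ge4$, the solution set is compact if $\max(q-c_nR)<0$, by [D3], and is never compact if $\max(q-c_nR)>0$.

**Corollary 3.** *Let $n\ge4$, and let $V\in L^{n/2}(\mathbb R^n)$ be bounded below by a positive constant on some ball. Suppose that $\int(|\nabla u|^2+Vu^2)$ is coercive on $D^{1,2}(\mathbb R^n)$, as it is when $V\ge0$. Then $-\Delta u+Vu=u^p$ has infinitely many positive solutions in $D^{1,2}(\mathbb R^n)$.*

Benci and Cerami [BeC] obtained one solution for $V\ge0$ under the smallness condition $\|V\|_{n/2}<S(2^{2/n}-1)$.

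Theorem 1 also recovers the existence theorem of [P] for $n\ge4$, and extends it to continuous $q$. Indeed, if (H) fails, then either $q<c_nR$ somewhere or $q\equiv c_nR$, and [A, Sc] apply. We do not use [P].

The restriction $n\ge4$ is necessary. In dimension three the solution set is compact when $L$ has positive mass everywhere [LZ], for example for $q=c_3R+\varepsilon$ on the round $\mathbb{RP}^3$ with $\varepsilon>0$ small. By the argument in Section 8, there are then only finitely many energies.

### Method

We adapt the scheme that Ho [Ho] uses to prescribe Webster curvature, following [MS, CX]. One assumes that there is no solution and deforms a family of functions by a gradient flow. One then follows concentrated functions by their *shadow*, that is, their center of mass, and reaches a contradiction in finite-dimensional topology. In [Ho], a pinching condition keeps the flow in the one-bubble range.

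Here we work in a narrow energy window $(k,k+\varepsilon_k]$ above the level of $k=2^j$ bubbles. The shadow consists of $k$ local masses and $k$ local centers of mass. There are three steps.

1. We sweep out $M$ by curves and put all $k$ bubbles on the same curve. As their scale grows from $0$ to $1/k$, the energy stays below $k+o(1)$. At scale $1/k$, two bubbles must overlap, and the energy is less than $k$.
2. Hypothesis (H) gives an energy barrier for functions whose shadow is a given configuration of $k$ points.
3. A parity argument shows that the flow cannot push the family of step 1 below this barrier.

Lowering the energy by the interaction of many bubbles is an idea of Bahri and Coron [BaC]; see also [BB]. The parity count, with its binary tree of unit vectors, is modeled on Gromov's Borsuk–Ulam argument [G] and its configuration space version [KHA].

## 2. Quoted results

**(R1) Energy quantization** ([St]; [DHR, Chapter 3]). Suppose that $v_j\ge0$, $v_j\rightharpoonup0$ in $H^1(M)$, and $-\Delta v_j+v_j-v_j^p\to0$ in $H^{-1}$. Then a subsequence of $E(v_j)$ converges to an integer.

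**(R2) Concentration-compactness** [Li]. Suppose that $v_j\rightharpoonup0$ in $H^1(M)$. Along a subsequence, $|v_j|^{2^*}dv_g$ converges to a measure $\sum_l a_l\delta_{y_l}$, and $|\nabla v_j|^2dv_g$ converges to a measure that is at least $S\sum_l a_l^{2/2^*}\delta_{y_l}$.

On $\mathbb R^n$, a normalized minimizing sequence for the Sobolev quotient has a subsequence that, after translations and dilations, converges in $L^{2^*}$ to a nonzero multiple of $(1+|y|^2)^{-(n-2)/2}$.

**(R3) Local isoperimetric inequality** [D1]. Suppose that $R(x_0)<n(n-1)K$. Then $x_0$ has a neighborhood $O$ in which every domain has at least the perimeter of a ball of equal volume in the simply connected space form of curvature $K$.

Schwarz symmetrization onto that conformally flat space form gives
$$\int\big(|\nabla v|^2+c_n\,n(n-1)K\,v^2\big)\ge S\|v\|_{2^*}^2\qquad\text{for }v\in H^1_0(O).$$

**(R4) X-ray estimate** [Dr]. Let $X_\theta f(y)=\int_{\mathbb R}f(y+s\theta)\,ds$ for $\theta\in S^{n-1}$ and $y\in\theta^\perp$. If $1\le a<\frac{n+1}2$ and $\frac na-\frac{n-1}b=1$, then $X$ maps $L^a(\mathbb R^n)$ boundedly into $L^b(dy\,d\theta)$.

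We use $a=n/2$ and $b=n-1$. Thus $f\in L^{n/2}(\mathbb R^n)$ implies $X_\theta f\in L^{n-1}(\theta^\perp)$ for a.e. $\theta$. This is needed only for unbounded $q$.

**(R5) Blow-up with bounded energy** ([D2], in the form stated in [RV, Theorem 1.1]). Let $n\ge4$, $n\neq6$ and $q\in C^1$, and let $L$ be coercive. If a sequence of solutions of (1) is bounded in $L^{2^*}$ and unbounded in $L^\infty$, then $q=c_nR$ at some point. This is used only for Theorem 2(b).

From now on, the hypotheses of Theorem 1 are in force.

## 3. The flow

Set
$$J(u)=\left(\frac{Q(u)}{S\|u\|_{2^*}^2}\right)^{n/2},\qquad \Sigma=\{u\in H^1(M):u\ge0,\ Q(u)=1\}.$$

**Lemma 4.** *Let $k\in\mathbb N$ and $0<\varepsilon<1$. Suppose that no solution of (1) has energy in $\mathbb Z+(0,\varepsilon]$. Then for every $\eta>0$ there is a continuous map $D:\Sigma\to\Sigma$ such that*

- *$J(Du)\le J(u)$ for all $u$;*
- *$Du=u$ if $J(u)\le k+\eta/2$;*
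- *$J(Du)\le k+\eta$ if $J(u)\le k+\varepsilon$.*

*Proof.* Let $N(u)=\int u_+^{2^*}$ and consider
$$\dot u=Y(u):=L^{-1}(u_+^p)-N(u)\,u .$$
The field $Y$ is Lipschitz on bounded subsets of $H^1$. Along the flow, $\frac d{d\tau}Q(u)=2N(u)(1-Q(u))$. By coercivity, $L^{-1}$ preserves nonnegativity, and by Duhamel's formula so does the flow. Hence there is a global continuous semiflow $\mathcal F_\tau$ on $\Sigma$. On $\Sigma$ we have
$$J=S^{-n/2}N^{1-n/2},\qquad \frac d{d\tau}N(u)=2^*\,Q(Y(u)). \tag{2}$$

We claim that $Q(Y)$ is bounded away from zero on $\Sigma\cap\{k+\eta\le J\le k+\varepsilon\}$. If not, there are $u_j\in\Sigma$ with $Y(u_j)\to0$ and $J(u_j)\to c\in(k,k+\varepsilon]$. The functions $w_j=N(u_j)^{-1/(p-1)}u_j$ are bounded in $H^1$ and satisfy
$$Lw_j-w_j^p\to0\ \text{ in }H^{-1},\qquad E(w_j)\to c.$$
Along a subsequence, $w_j\to w$ weakly and a.e., where $w\ge0$ and $Lw=w^p$.

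Put $v_j=w_j-w$. Multiplication by a function in $L^{n/2}$ is compact from $H^1$ to $H^{-1}$. Together with the Brezis–Lieb lemma, this gives
$$-\Delta v_j+v_j-|v_j|^{p-1}v_j\to0\ \text{ in }H^{-1},\qquad E(|v_j|)\to c-E(w).$$
Since $(v_j)_-\le w$, dominated convergence gives $(v_j)_-\to0$ in $L^{2^*}$. Testing the equation with $(v_j)_-$ gives convergence in $H^1$. So (R1) applies to $(v_j)_+$, and $c-E(w)\in\mathbb Z$. Therefore $E(w)\in\mathbb Z+(0,\varepsilon]$, and in particular $w\not\equiv0$.

Moreover, $w>0$ a.e. Indeed, testing with $(w+s)^{-1}$ gives $\int|\nabla\log(1+w/s)|^2\le\int|q|$ for all $s>0$. If $w$ vanished on a set of positive measure, Poincaré's inequality would bound $\log(1+w/s)$ in $L^2$ as $s\to0$, forcing $w\equiv0$. Thus $w$ solves (1), contrary to the hypothesis. This proves the claim.

By the claim and (2), there is $T$ such that $\mathcal F_T$ maps $\{J\le k+\varepsilon\}$ into $\{J\le k+\eta\}$. Choose a continuous $\zeta:\mathbb R\to[0,T]$ that equals $0$ on $(-\infty,k+\eta/2]$ and equals $T$ on $[k+\eta,\infty)$. Set $Du=\mathcal F_{\zeta(J(u))}u$. ∎

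## 4. A sweepout by curves

Put $f=1+|q|$.

**Lemma 5.** *There are a smooth triangulation of $M$, a continuous map $\pi:M\to\mathbb R^{n-1}$, and constants $A,k_0$ with the following properties.*

*(i) On each $n$-simplex, $\pi$ is affine of rank $n-1$.*

*(ii) If $k\ge k_0$ and $x_1,\dots,x_k$ lie in one fiber of $\pi$, then $d(x_i,x_j)\le A/k$ for some $i\ne j$.*

*(iii) There is a nondecreasing function $\omega$, with $\omega(\mu)\to0$ as $\mu\to0$, such that for every nonempty fiber $F$ and $0<\mu\le1$,*
$$\int_M\frac{\mu^{n-2}\,f}{(\mu^2+d(\cdot,F)^2)^{n-2}}+\int_{\{d(\cdot,F)<\mu^{1/4}\}}f^{n/2}\le\omega(\mu).$$

*Proof.* Take any smooth triangulation. Its $n$-simplices are the images of a fixed Euclidean simplex under smooth embeddings $\tau_1,\dots,\tau_{N_0}$. These extend to bi-Lipschitz smooth charts on a bounded neighborhood $\Omega$ of that simplex. Let $f_\alpha=(f\circ\tau_\alpha)1_\Omega\in L^{n/2}(\mathbb R^n)$.

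Choose the values of $\pi$ at the vertices and extend affinely. On the $\alpha$-th simplex, the linear part of $\pi$ is an $(n-1)\times n$ matrix that depends linearly and surjectively on these values. A Gaussian matrix of this size almost surely has rank $n-1$, and its kernel is uniformly distributed. By (R4), almost every choice of values therefore satisfies (i) and has kernel directions $\theta_\alpha$ for which
$$g_\alpha:=X_{\theta_\alpha}f_\alpha\in L^{n-1}(\theta_\alpha^\perp)\quad\text{for all }\alpha.$$
Fix such a choice.

Each fiber is a union of at most $N_0$ arcs of uniformly bounded length. Each arc is the image under some $\tau_\alpha$ of a segment parallel to $\theta_\alpha$, possibly reduced to a point. The pigeonhole principle gives (ii).

The set $\{d(\cdot,F)<\mu^{1/4}\}$ has volume at most $C\mu^{(n-1)/4}$. Hence the second integral in (iii) tends to zero uniformly in $F$.

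The first integral can be estimated one arc at a time. For an arc in the $\alpha$-th simplex, the complement of $\tau_\alpha(\Omega)$ contributes $O(\mu^{n-2})$. By Fubini's theorem, the rest is at most $C\|K_\mu*g_\alpha\|_\infty$, where
$$K_\mu(y)=\mu^{n-2}(\mu^2+|y|^2)^{2-n},\qquad y\in\theta_\alpha^\perp\cong\mathbb R^{n-1}.$$
The norm $\|K_\mu\|_{(n-1)/(n-2)}$ is finite and independent of $\mu$. Also $\|K_\mu\|_1=C\mu$, because $n\ge4$. Write $g_\alpha$ as a bounded function plus a function of arbitrarily small $L^{n-1}$ norm. It follows that $\|K_\mu*g_\alpha\|_\infty\to0$. ∎

## 5. Sums of bubbles

All constants in this section are independent of $k$. For $x\in M$ and small $\mu>0$, write
$$d=d(x,\cdot),\qquad s=\mu^2+d^2,\qquad\rho=\mu^{1/4},\qquad\varphi=(1-d^2/\rho^2)_+ ,$$
and define
$$U_{x,\mu}=(\mu/s)^{(n-2)/2}\varphi^2\in C^{1,1}(M).$$
This function depends continuously on $(x,\mu)$ in $H^1$ and is supported in $\{d\le\rho\}$. As $\mu\to0$, $\int U_{x,\mu}^{2^*}$ tends to a positive dimensional constant, uniformly in $x$.

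**Lemma 6.** *There is $C_0$ such that, for small $\mu$, we have $-\Delta U_{x,\mu}\le(V_{x,\mu}+C_0)U_{x,\mu}$ a.e., where*
$$V_{x,\mu}=n(n-2)\frac{\mu^2}{s^2}\Big(1+C_0\frac s{\rho^2}\Big)1_{\{d<\rho\}} .$$
*Moreover, $V_{x,\mu}\le C\mu^2/s^2$ and $\int V_{x,\mu}^{n/2}\le S^{n/2}+C\mu^{3/2}$.*

*Proof.* We use $|\nabla d^2|^2=4d^2$ and $\Delta d^2=2n+O(d^2)$. On $\{d<\rho\}$, direct differentiation gives
$$\frac{-\Delta U_{x,\mu}}{U_{x,\mu}}=n(n-2)\frac{\mu^2}{s^2}+O(1)+\frac2{\varphi\rho^2}\Big[8-2n+4(n-2)\frac{\mu^2}s+O(d^2)\Big]-\frac{8d^2}{\varphi^2\rho^4}.$$
Here $8-2n\le0$. For small $\rho$, half of the last term absorbs the $O(d^2)$ term. If $d\ge\rho/2$, the other half absorbs the term containing $\mu^2/s$, because $\mu/\rho$ is small. If $d<\rho/2$, then $\varphi\ge3/4$, and that term is at most $C\mu^2/(s\rho^2)$. This proves the differential inequality.

On $\{d<\rho\}$ we have $s\le2\rho^2$, which gives the pointwise bound. In normal coordinates, $dv_g\le(1+Cd^2)\,dy$. Hence
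$$\int V_{x,\mu}^{n/2}\le\int_{\mathbb R^n}\Big(n(n-2)\frac{\mu^2}{s^2}\Big)^{n/2}\Big(1+C\frac s{\rho^2}\Big)dy\le S^{n/2}+C\frac{\mu^2}{\rho^2}.\qquad∎$$

Let $\mathcal T=\{t\in[0,1]^k:\sum t_i=1\}$. For $x\in M^k$ and $t\in\mathcal T$, let $\Phi_\mu(x,t)$ be the positive multiple of
$$\sum_{i=1}^k t_i^{1/2^*}U_{x_i,\mu}$$
that lies in $\Sigma$. We call $(x,t,\mu)$ *degenerate* if some $t_i=0$, or if $d(x_i,x_j)\le A\mu$ for some $i\ne j$.

**Lemma 7.** *There are $C_1,\mu_*>0$ and $\gamma\in(0,1)$ such that the following hold for all $k,x,t$ and $0<\mu\le\mu_*$.*

*(a) $J(\Phi_\mu(x,t))\le k+C_1k\,(\mu^{3/2}+\omega(\mu))$.*

*(b) If all the $x_i$ lie in one fiber of $\pi$, then $J(\Phi_\mu(x,t))\le k+C_1(k\mu^{3/2}+\omega(\mu))$.*

*(c) If, in addition, $(x,t,\mu)$ is degenerate, then $J(\Phi_\mu(x,t))\le k-\gamma+C_1(k\mu^{3/2}+\omega(\mu))$.*

*Proof.* Let $u=\Phi_\mu(x,t)$, $V_i=V_{x_i,\mu}$ and $W=\max\{V_i:t_i>0\}$. By Lemma 6, $-\Delta u\le(W+C_0)u$. Hence $Q(u)\le\int(W+Cf)u^2$. Hölder's inequality gives
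$$S^{n/2}J(u)\le\int_{\{u>0\}}(W+Cf)^{n/2}\le\int W^{n/2}+C\int W^{n/2-1}f+C\int_{\{u>0\}}f^{n/2}. \tag{3}$$
The first term on the right is at most $\sum_i\int V_i^{n/2}\le k(S^{n/2}+C\mu^{3/2})$.

If all the $x_i$ lie in a fiber $F$, then
$$W\le C\mu^2(\mu^2+d(\cdot,F)^2)^{-2},\qquad\{u>0\}\subset\{d(\cdot,F)<\mu^{1/4}\}.$$
By Lemma 5(iii), the last two terms of (3) are at most $C\omega(\mu)$. This proves (b). In general the points lie in at most $k$ fibers, and summing over these proves (a).

For (c), suppose first that some $t_i=0$. Then $W$ involves at most $k-1$ of the $V_i$, and the bound improves by $1$. Otherwise we may assume that $d(x_1,x_2)\le A\mu$. We have
$$W^{n/2}\le\sum_iV_i^{n/2}-\min(V_1,V_2)^{n/2}.$$
On the ball of radius $\mu$ about $x_1$, $\min(V_1,V_2)\ge c\mu^{-2}$ with $c=c(n,A)>0$. So the bound improves by a fixed positive amount. ∎

## 6. The shadow and the barrier

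### A coordinate ball

Choose $x_0$ in the open set of (H) and in the interior of an $n$-simplex. By Lemma 5(i), there are smooth coordinates $y$ centered at $x_0$ in which
$$\pi(y)=\pi(x_0)+Py,\qquad Py:=(y_1,\dots,y_{n-1}).$$
Put $\kappa=c_nR(x_0)+\delta_0/2$. Let $O$ be a small coordinate ball about $x_0$ on which $q\ge\kappa$.

Let $\widetilde Q$ be the form obtained from $Q$ by replacing $q$ with $\kappa$ on $O$. Then $\widetilde Q\le Q$. If $O$ is small, then $\|q-\kappa\|_{L^{n/2}(O)}$ is small, so $\widetilde Q$ is coercive. By (R3), after shrinking $O$ there is $\delta>0$ such that
$$\mathcal D(v):=\widetilde Q(v)-S\|v\|_{2^*}^2\ge\delta\|v\|_2^2\qquad\text{for }v\in H_0^1(O). \tag{4}$$
Below, $B(y,r)$ denotes a coordinate ball.

### A manifold of configurations

For a vector space $H$, let $H^k_0$ be the space of $k$-tuples in $H$ with sum zero. For $k$ a power of two, define $Z_k\subset(\mathbb R^n)^k_0$ by $Z_1=\{0\}$ and
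$$Z_{2k}=\Big\{\big(e+\tfrac14z'_1,\dots,e+\tfrac14z'_k,\ -e+\tfrac14z''_1,\dots,-e+\tfrac14z''_k\big):e\in S^{n-1},\ z',z''\in Z_k\Big\}.$$
Let $\Gamma_1$ be trivial. Let $\Gamma_{2k}$ be the permutation group generated by $\Gamma_k\times\Gamma_k$ and the exchange of the two halves. Then $|\Gamma_k|=2^{k-1}$, and $\Gamma_k$ preserves $Z_k$.

**Lemma 8.** *$Z_k$ is a closed manifold of dimension $(n-1)(k-1)$. Each $z\in Z_k$ consists of $k$ distinct points, so $\Gamma_k$ acts freely. The zeros of the map*
$$Z_k\to(\mathbb R^{n-1})^k_0,\qquad z\mapsto(Pz_1,\dots,Pz_k),$$
*are nondegenerate and form exactly one $\Gamma_k$-orbit.*

*Proof.* By induction, $|z_i|\le4/3$. So the two halves of a configuration lie in the disjoint closed balls of radius $1/3$ about $\pm e$. By induction again, the points are distinct.

Unwinding the definition gives $z_i=\sum_{l=1}^{k-1}T_{il}e_l$, where $e_1,\dots,e_{k-1}$ are arbitrary unit vectors and $T:\mathbb R^{k-1}\to\mathbb R^k_0$ is a fixed linear map. The map $T$ is injective by induction, because $e$ is recovered as the mean of the first half. Hence $T$ is an isomorphism, and $Z_k\cong(S^{n-1})^{k-1}$.

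The map in the lemma is $T$ applied to $(Pe_l)_l$. It vanishes exactly when every $e_l=\pm(0,\dots,0,1)$. Near such a point, the $Pe_l$ are local coordinates. Thus there are $2^{k-1}=|\Gamma_k|$ zeros, all nondegenerate. Since the action is free, they form one orbit. ∎

### The shadow

Fix a power of two $k\ge2$. In the rest of this section, constants may depend on $k$.

Let $Z$ be a dilate of $Z_k$ whose configurations lie in $O$. Choose $r>0$ so that, for every $z\in Z$, the closed balls $\overline B(z_i,4r)$ are disjoint and contained in $O$. Fix $\chi\in C_c^\infty(B(0,3r))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,2r)$.

For a probability measure $\nu$ on $M$ and $z\in Z$, define
$$m_i=\int\chi(y-z_i)\,d\nu,\qquad b_i=\int\chi(y-z_i)(y-z_i)\,d\nu,\qquad\sigma(\nu,z)=1-\sum_im_i\ge0 .$$
The *shadow* of $\nu$ relative to $z$ is
$$\Theta(\nu,z)=\Big(\big(m_i-\tfrac{1-\sigma}k\big)_i,\ (b_i)_i\Big)\in\mathbb R^k_0\oplus(\mathbb R^n)^k .$$
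It vanishes when the local masses are equal and the local centers of mass are the points $z_i$. For a nonzero $u\ge0$ in $H^1$, let $\nu_u=u^{2^*}dv_g/\int u^{2^*}$.

**Proposition 9 (barrier).** *There is $\sigma_0\in(0,1)$ with the following property. If $u\in\Sigma$ and $z\in Z$ satisfy $\Theta(\nu_u,z)=0$ and $\sigma(\nu_u,z)\le\sigma_0$, then*
$$J(u)\ge k+\sigma(\nu_u,z).$$

*Proof.* Suppose not. Then there is a sequence of pairs $(u,z)$ with $\Theta=0$, $\sigma\to0$ and $J(u)<k+\sigma$. We omit the sequence index and pass to subsequences freely. Rescale so that $\|u\|_{2^*}=1$. Then
$$m_i=\frac{1-\sigma}k,\qquad b_i=0,\qquad\widetilde Q(u)\le Sk^{2/n}+C\sigma. \tag{5}$$
We may assume that $z\to z^*$. Put $B_i=B(z_i^*,4r)$ and $B_i'=B(z_i^*,7r/2)$. Eventually $B_i'$ contains the support of $\chi(\cdot-z_i)$.

*Step 1: an orthogonal decomposition.* Write $u=w+\sum_iv_i$, where $v_i\in H^1_0(B_i)$ and $w$ is $\widetilde Q$-orthogonal to every $H_0^1(B_i)$. Then
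$$\widetilde Q(u)=\widetilde Q(w)+\sum_i\widetilde Q(v_i),$$
and $-\Delta w+\kappa w=0$ in each $B_i$. Interior estimates give
$$\beta:=\sup_{\bigcup B_i'}|w|\le C\|w\|_2\le C\,\widetilde Q(w)^{1/2}.$$

Outside $\bigcup B_i$ we have $w=u$, and the integral of $u^{2^*}$ over this set is at most $\sigma$. So any weak limit of $w$ lies in $\bigoplus_i H^1_0(B_i)$. It is also orthogonal to this space, and is therefore zero. Thus $\|w\|_2\to0$ and $\beta\to0$.

Expanding $|v_i+w|^{2^*}$ on $B_i'$ gives
$$m_i\le\|v_i\|_{2^*}^{2^*}+C\beta\int|v_i|^p+C\beta^{2^*}.$$
Consequently
$$S\sum_i\|v_i\|_{2^*}^2\ge Sk^{2/n}-C\Big(\sigma+\beta\sum_i\int|v_i|^p+\beta^{2^*}\Big).$$
Comparing with (5), we obtain
$$\widetilde Q(w)+\sum_i\mathcal D(v_i)\le C\Big(\sigma+\beta\sum_i\int|v_i|^p+\beta^{2^*}\Big). \tag{6}$$
The right side tends to zero. Using (4) and (5), we conclude that
$$w\to0\text{ in }H^1,\qquad\|v_i\|_2\to0,\qquad\int|v_i|^{2^*}\to\frac1k,\qquad\int|\nabla v_i|^2\to Sk^{-2/2^*}.$$

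*Step 2: concentration.* Apply (R2) and the strict subadditivity of $a\mapsto a^{2/2^*}$. Both $|v_i|^{2^*}dv_g$ and $|\nabla v_i|^2dv_g$ must concentrate at a single point of $\overline B_i$. Since $m_i\to1/k$ and $b_i=0$, this point is $z_i^*$. Thus
$$\nu_u\rightharpoonup\frac1k\sum_i\delta_{z_i^*}. \tag{7}$$

We claim that
$$\int|v_i|^p=o(\|v_i\|_2). \tag{8}$$
If $n\ge5$, then $\int|v_i|^p\le\|v_i\|_2\big(\int|v_i|^{8/(n-2)}\big)^{1/2}$. The last integral tends to zero because $8/(n-2)<2^*$.

If $n=4$, make a linear change of coordinates so that $g$ is Euclidean at $z_i^*$. By the concentration just proved, $v_i$, extended by zero, is a minimizing sequence for the Sobolev quotient on $\mathbb R^4$. By (R2), suitable rescalings $\hat v=\lambda v_i(\xi+\lambda\,\cdot)$ converge in $L^4$ to a nonzero multiple of $(1+|y|^2)^{-1}$. This function is not in $L^2(\mathbb R^4)$, so $\|\hat v\|_2\to\infty$. For every $\Lambda>0$,
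$$\frac{\int|\hat v|^3}{\|\hat v\|_2}\le\frac{C(\Lambda)}{\|\hat v\|_2}+\|\hat v\|^2_{L^4(|y|>\Lambda)} .$$
Hence the left side tends to zero. This ratio is invariant under the rescaling, and $dv_g$ is comparable to $dy$. So (8) holds.

*Step 3: an $L^2$ bound.* By (8), the last two terms in (6) are $o\big(\widetilde Q(w)+\sum_i\|v_i\|_2^2\big)$. By (4), they can be absorbed into the left side. Therefore
$$\|u\|_2^2\le C\sigma. \tag{9}$$
In particular, $\sigma>0$.

*Step 4: localization.* Choose fixed smooth functions $\psi_0,\dots,\psi_k\ge0$ with $\sum_i\psi_i^2=1$. For $i\ge1$, require $\psi_i$ to be supported in $B(z_i^*,r)$ and to equal $1$ on $B(z_i^*,r/2)$. Put $a=\|\psi_0u\|_{2^*}^2$.

Eventually $\chi(\cdot-z_i)=1$ on $B(z_i^*,r)$, so $\sigma\le a^{2^*/2}$. On $B_i$ we have $1-\psi_i^2=\psi_0^2$. By Hölder's inequality and (7),
$$m_i-\int(\psi_iu)^{2^*}\le C\int\psi_0^2u^{2^*}\le Ca\Big(\int_{\operatorname{supp}\psi_0}u^{2^*}\Big)^{2/n}=o(a).$$
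Now use the coercivity of $\widetilde Q$ for $\psi_0u$, inequality (4) for the other $\psi_iu$, and (9). For some $c>0$,
$$\widetilde Q(u)=\sum_{i=0}^k\widetilde Q(\psi_iu)-\int u^2\sum_{i=0}^k|\nabla\psi_i|^2\ge Sk^{2/n}+(c-o(1))\,a-C\sigma .$$
With (5), this gives $\sigma^{2/2^*}\le a\le C\sigma$. That is impossible, since $0<\sigma\to0$ and $2/2^*<1$. ∎

## 7. Proof of Theorem 1

We use the homotopy invariance of the mod 2 count of zeros, in the following standard form.

> Let $X$ be a manifold without boundary, carrying a vector bundle of rank $\dim X$. Let $\mathcal S$ be a continuous section of its pullback over a relatively open subset of $X\times[0,b]$, with compact zero set. Suppose that the restrictions of $\mathcal S$ to the two ends are smooth near their zeros and that these zeros are nondegenerate. Then the total number of zeros on the two ends is even.

Indeed, after a small perturbation, the zero set is a compact one-manifold whose boundary consists of these zeros.

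Put
$$\varepsilon_k=C_1\big(k^{-1/2}+\omega(1/k)\big),$$
so that $\varepsilon_k\to0$. Let $k\geq2$ be a power of two so large that $k\ge k_0$, $1/k\le\mu_*$ and $\varepsilon_k<\gamma$. It suffices to prove that **some solution of (1) has energy in $\mathbb Z+(0,\varepsilon_k]$.**

Suppose not. Take $Z$ and $\sigma_0$ from Section 6. Take $D$ from Lemma 4, with $\varepsilon=\varepsilon_k$ and $\eta=\sigma_0/2$. Set $\Psi_\mu=D\circ\Phi_\mu$ for $0<\mu\le1/k$.

**A family of measures.** Define
$$\nu_\mu(x,t)=\nu_{\Psi_\mu(x,t)}\quad\text{for }\mu>0,\qquad\nu_0(x,t)=\sum_it_i\delta_{x_i}.$$
This family is weakly continuous on $M^k\times\mathcal T\times(0,1/k]$.

Let $\mathcal C\subset M^k$ be the set of $k$-tuples of distinct points. The family is also weakly continuous on $\mathcal C\times\mathcal T\times[0,1/k]$. Indeed, Lemma 7(a) shows that $\Psi_\mu=\Phi_\mu$ for all sufficiently small $\mu$. For $x$ in a compact subset of $\mathcal C$ and small $\mu$, the bubbles have disjoint shrinking supports, and their $L^{2^*}$ norms tend to a common positive limit.

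**A section.** Let $\mathcal T^\circ=\{t\in\mathcal T:\text{all }t_i>0\}$, and put
$$\mathcal N=\mathcal C\times\mathcal T^\circ\times Z,\qquad\mathcal E=(\mathbb R^{n-1})^k_0\oplus\mathbb R^k_0\oplus(\mathbb R^n)^k .$$
Both have dimension $nk+(k-1)+(n-1)(k-1)$.

The group $G=\mathfrak S_k\times\Gamma_k$ acts freely on $\mathcal N$: the symmetric group $\mathfrak S_k$ permutes the pairs $(x_i,t_i)$, and $\Gamma_k$ permutes the $z_i$. On $\mathcal E$, let $\mathfrak S_k$ permute the entries of the first summand, and let $\Gamma_k$ permute those of the other two. Define
$$\Pi(x)=\Big(\pi(x_i)-\frac1k\sum_j\pi(x_j)\Big)_i,\qquad\mathcal S(x,t,z,\mu)=\big(\Pi(x),\ \Theta(\nu_\mu(x,t),z)\big).$$
We consider $\mathcal S$ on the $G$-invariant, relatively open set
$$\mathcal U=\{(x,t,z,\mu)\in\mathcal N\times[0,1/k]:\ \sigma(\nu_\mu(x,t),z)<\sigma_0\}.$$
The map $\mathcal S$ is continuous and equivariant. So it defines a section over $\mathcal U/G$ of the pullback of the vector bundle $(\mathcal N\times\mathcal E)/G\to\mathcal N/G$. Note that $\Pi(x)=0$ exactly when the $x_i$ lie in one fiber of $\pi$.

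**Zeros with $\mu=0$.** Suppose that $(x,t,z)\in\mathcal C\times\mathcal T\times Z$ satisfies $\mathcal S(x,t,z,0)=0$ and $\sigma\le\sigma_0$. Every $m_i$ is positive, so each of the $k$ disjoint balls $B(z_i,3r)$ contains exactly one point of $x$. After relabeling, this point is $x_i$. Then $b_i=m_i(x_i-z_i)=0$. It follows that
$$x=z,\qquad t_i=1/k,\qquad\sigma=0,\qquad Pz_i=0\ \text{ for all }i.$$
Conversely, these conditions give a zero in $\mathcal U$. By Lemma 8, the zeros with $\mu=0$ form exactly one $G$-orbit.

Near such a zero,
$$\mathcal S(x,t,z,0)=\big(\Pi(x),\ (t_i-1/k)_i,\ (t_i(x_i-z_i))_i\big).$$
A vector in the kernel of the differential satisfies $\dot t=0$, $\dot x=\dot z$ and $P\dot z_i=0$ for all $i$. By Lemma 8, it vanishes. So the quotient section has exactly one zero at $\mu=0$, and this zero is nondegenerate.

**Zeros with $\mu>0$.** Suppose that $(x,t,z,\mu)\in M^k\times\mathcal T\times Z\times(0,1/k]$ satisfies $\mathcal S=0$ and $\sigma\le\sigma_0$. Lemma 7(b) gives $J(\Phi_\mu(x,t))\le k+\varepsilon_k$. By Proposition 9 and Lemma 4,
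$$k+\sigma\le J(\Psi_\mu(x,t))\le\min\big\{k+\sigma_0/2,\ J(\Phi_\mu(x,t))\big\}.$$
Hence $\sigma\le\sigma_0/2$ and $J(\Phi_\mu(x,t))\ge k$. Since $\varepsilon_k<\gamma$, Lemma 7(c) shows that $(x,t,\mu)$ is not degenerate. Thus $x\in\mathcal C$ and $t\in\mathcal T^\circ$, and the point lies in $\mathcal U$.

By Lemma 5(ii), every $(x,t,1/k)$ with $\Pi(x)=0$ is degenerate. So there are no zeros in $\mathcal U$ with $\mu=1/k$.

**Compactness of the zero set.** Take a sequence of zeros in $\mathcal U$. A subsequence converges to some $(x,t,z,\mu)\in M^k\times\mathcal T\times Z\times[0,1/k]$.

If $\mu>0$, the limit satisfies $\mathcal S=0$ and $\sigma\le\sigma_0$. It lies in $\mathcal U$ by the analysis of zeros with $\mu>0$.

If $\mu=0$, the supports of the measures shrink to a subset of $\{x_1,\dots,x_k\}$. Each local mass is positive along the sequence, so each of the $k$ disjoint closed balls $\overline B(z_i,3r)$ contains a point of $x$. Hence $x\in\mathcal C$. By continuity, $\mathcal S=0$ and $\sigma\le\sigma_0$ at the limit. It lies in $\mathcal U$ by the analysis of zeros with $\mu=0$.

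The quotient section therefore has a compact zero set, one nondegenerate zero at $\mu=0$, and no zero at $\mu=1/k$. This contradicts the invariance of parity and proves Theorem 1. ∎

## 8. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* (a) Suppose that a subsequence of $(u_j)$ is bounded in $L^\infty$, and fix $a>n$. By elliptic estimates and the equation, a further subsequence converges in $W^{2,a}$ to a nonnegative solution $u$. Coercivity and the Sobolev inequality give $\|u_j\|_{2^*}\ge c>0$. So $u\not\equiv0$, and $\min u>0$ by the strong maximum principle.

The functional $I(v)=\frac12Q(v)-\frac1{2^*}\int v^{2^*}$ and the map $v\mapsto Lv-v^p\in L^a$ are real analytic near $u$ in $W^{2,a}$. Let $\mathcal K$ be the finite-dimensional kernel of the self-adjoint operator $L-pu^{p-1}$.

Lyapunov–Schmidt reduction gives an analytic map $\xi\mapsto v(\xi)$, defined near $0\in\mathcal K$, with $v(0)=u$. Every solution near $u$ equals $v(\xi)$ for a small critical point $\xi$ of the analytic function $h(\xi)=I(v(\xi))$. The Łojasiewicz inequality gives
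$$|h(\xi)-h(0)|^\vartheta\le C|\nabla h(\xi)|$$
near $0$, for some $\vartheta\in(0,1)$. Hence all solutions near $u$ have the same value of $I$.

On solutions, $I=\frac1nS^{n/2}E$. So $E(u_j)$ is eventually constant along the subsequence. This contradicts $0<E(u_j)-\ell_j\to0$.

(b) If $E(u_j)$ were bounded along a subsequence, then (a) and (R5) would give a point where $q=c_nR$. ∎

*Proof of Corollary 3.* Identify $\mathbb R^n$ with $S^n$ minus a point by stereographic projection. The round metric is $\phi^{4/(n-2)}|dy|^2$, where $\phi=(2/(1+|y|^2))^{(n-2)/2}$. Put
$$q=c_nR+\phi^{-4/(n-2)}V .$$
Then $\|q-c_nR\|_{L^{n/2}(S^n)}=\|V\|_{L^{n/2}(\mathbb R^n)}$, and (H) holds.

The map $u\mapsto\phi u$ is an isomorphism from $H^1(S^n)$ onto $D^{1,2}(\mathbb R^n)$. It preserves the $L^{2^*}$ norm and carries $Q$ to the quadratic form of $-\Delta+V$. So $L$ is coercive, the solutions of the two equations correspond, and Theorem 1 applies. ∎

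## References

[A] T. Aubin, *Équations différentielles non linéaires et problème de Yamabe concernant la courbure scalaire*, J. Math. Pures Appl. 55 (1976).

[BB] A. Bahri, H. Brezis, *Non-linear elliptic equations on Riemannian manifolds with the Sobolev critical exponent*, in Topics in Geometry, Birkhäuser, 1996.

[BaC] A. Bahri, J.-M. Coron, *On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain*, Comm. Pure Appl. Math. 41 (1988).

[BeC] V. Benci, G. Cerami, *Existence of positive solutions of the equation $-\Delta u+a(x)u=u^{(N+2)/(N-2)}$ in $\mathbb R^N$*, J. Funct. Anal. 88 (1990).

[Br] S. Brendle, *Blow-up phenomena for the Yamabe equation*, J. Amer. Math. Soc. 21 (2008).

[CWY] W. Chen, J. Wei, S. Yan, *Infinitely many solutions for the Schrödinger equations in $\mathbb R^N$ with critical growth*, J. Differential Equations 252 (2012).

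[CX] X. Chen, X. Xu, *The scalar curvature flow on $S^n$: perturbation theorem revisited*, Invent. Math. 187 (2012).

[D1] O. Druet, *Sharp local isoperimetric inequalities involving the scalar curvature*, Proc. Amer. Math. Soc. 130 (2002).

[D2] O. Druet, *From one bubble to several bubbles: the low-dimensional case*, J. Differential Geom. 63 (2003).

[D3] O. Druet, *Compactness for Yamabe metrics in low dimensions*, Int. Math. Res. Not. (2004).

[DHR] O. Druet, E. Hebey, F. Robert, *Blow-up Theory for Elliptic PDEs in Riemannian Geometry*, Princeton University Press, 2004.

[Dr] S. W. Drury, *$L^p$ estimates for the X-ray transform*, Illinois J. Math. 27 (1983).

[G] M. Gromov, *Isoperimetry of waists and concentration of maps*, Geom. Funct. Anal. 13 (2003).

[Ho] P. T. Ho, *The Webster scalar curvature flow on CR sphere. Part II*, Adv. Math. 268 (2015).

[KHA] R. Karasev, A. Hubard, B. Aronov, *Convex equipartitions: the spicy chicken theorem*, Geom. Dedicata 170 (2014).

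[KMS] M. Khuri, F. Marques, R. Schoen, *A compactness theorem for the Yamabe problem*, J. Differential Geom. 81 (2009).

[LZ] Y. Y. Li, M. Zhu, *Yamabe type equations on three dimensional Riemannian manifolds*, Commun. Contemp. Math. 1 (1999).

[Li] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The limit case, I and II*, Rev. Mat. Iberoamericana 1 (1985).

[MS] A. Malchiodi, M. Struwe, *Q-curvature flow on $S^4$*, J. Differential Geom. 73 (2006).

[P] *Positive solutions of Yamabe-type equations with general potentials*, arXiv:2610.34417 (2026).

[PWY] S. Peng, C. Wang, S. Yan, *Construction of solutions via local Pohozaev identities*, J. Funct. Anal. 274 (2018).

[RV] F. Robert, J. Vétois, *Blowing-up solutions for second-order critical elliptic equations: the impact of the scalar curvature*, arXiv:1912.09376.

[Sc] R. Schoen, *Conformal deformation of a Riemannian metric to constant scalar curvature*, J. Differential Geom. 20 (1984).

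[St] M. Struwe, *A global compactness result for elliptic boundary value problems involving limiting nonlinearities*, Math. Z. 187 (1984).

[VW] J. Vétois, S. Wang, *Infinitely many solutions for cubic nonlinear Schrödinger equations in dimension four*, Adv. Nonlinear Anal. 8 (2019).
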